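\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}[subsection]
\newenvironment{claimproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{L^1_{\mathrm{loc}}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Constant list size up to capacity for\\ Reed--Solomon codes on multiplicative subgroups}
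\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Reed--Solomon codes evaluated on a multiplicative subgroup achieve list-decoding capacity with constant list size, over almost all prime fields of sufficiently large polynomial size. Precisely, for every $\eps>0$ there are constants $L$ and $C$ such that, for every $n$ and in every characteristic apart from at most $n^C$ primes, the code of any rate $R$ on the $n$th roots of unity has at most $L$ codewords in each Hamming ball of relative radius $1-R-\eps$. The same holds for list recovery. The best previous bound was polynomial in $n$, and a recent construction of Alrabiah, Goyal and Guruswami shows that some primes must be excluded. We prove the bound over the complex numbers by potential theory, and then show that lists modulo all the remaining primes lift to the complex numbers.
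\end{abstract}

\section{Introduction}

List decoding~\cite{Eli57,Woz58} asks how many codewords can lie close to a single word. A code of length $n$ is \emph{$(\rho,L)$-list-decodable} if no Hamming ball of radius $\rho n$ contains more than $L$ codewords. More generally, it is \emph{$(\rho,\ell,L)$-list-recoverable} if, whenever each coordinate is given a set of at most $\ell$ allowed symbols, at most $L$ codewords use an allowed symbol in at least $(1-\rho)n$ coordinates. List decoding is the case $\ell=1$. At rate $R$, lists are exponentially large past the \emph{capacity} $1-R$. The best guarantee one can ask for is therefore radius $1-R-\eps$ with $L$ independent of $n$.

The Reed--Solomon code~\cite{RS60} of dimension $k$ on a set of $n$ field elements consists of the evaluations of the polynomials of degree less than $k$, and has rate $R=k/n$. Up to the Johnson radius $1-\sqrt R$, its lists are small~\cite{Joh62} and can be found efficiently~\cite{GS99}. Constant lists up to capacity are known for random evaluation points~\cite{BGM23,AGGLZ25} and for specially designed points in extension fields~\cite{AGG26b}. In most applications, however, the evaluation points form a multiplicative subgroup, so that encoding is a fast Fourier transform. This includes the classical cyclic Reed--Solomon codes and the prime-field versions of proof systems built on FRI~\cite{BBHR18}, where the list size enters the soundness error.

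For these codes, the first bound near capacity follows from the recent theorem of Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26}. In the form given in~\cite{Jer26,HKS26}, it says that every Reed--Solomon code of constant rate in characteristic $p>k$ has lists of size $n^{O_{R,\eps}(1)}$ at radius $1-R-\eps$. Dao, Kominers and Thaler, and Gabizon, obtain lists of size $O(n)$ in a range just past the Johnson radius (see the account in~\cite[Section~1.2]{CWYZ26}). It was conjectured in~\cite[Conjecture~1]{CGHLLPS26} that over prime fields the list size is in fact constant at every constant gap to capacity.

On the negative side, Krachun, Kazanin and Hab\"ock~\cite{KKH26} found large lists on multiplicative subgroups at a gap of order $1/\log n$. In fixed characteristic, lists can be super-polynomial at a constant gap~\cite{AGG26a,DKTZ26,Zhu26}. Closest to this paper, Alrabiah, Goyal and Guruswami~\cite{AGG26a} disproved the conjecture: for infinitely many primes $p$, the full-length code over $\F_p$ of rate about $1/3$ has $p$ codewords in a ball of relative radius about $1/2$. Deleting the evaluation point $0$ makes this an example on a subgroup of order $n=p-1$. It remained open whether unbounded lists are typical of subgroups, or depend on a special relation between $p$ and $n$.

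\paragraph{Subgroups have constant lists in almost every characteristic.}
Our main result shows that unbounded lists are exceptional.

\begin{theorem}[Constant lists up to capacity]\label{thm:main}
For every $\eps>0$ and integer $\ell\ge1$ there are constants $L$ and $C$ with the following property. For every $n\ge2$ there is a set $\mathcal B_n$ of primes, with product at most $2^{n^C}$, such that if $\F$ is a field whose characteristic is not in $\mathcal B_n$ and $H\subseteq\F^\times$ is a subgroup of order $n$, then the Reed--Solomon code on $H$ of any rate $R$ is $(1-R-\eps,\ell,L)$-list-recoverable.
\end{theorem}

In particular $|\mathcal B_n|\le n^C$. The set cannot be dropped: for $\eps<1/6$, the example above forces $n+1\in\mathcal B_n$ for infinitely many $n$. The theorem extends at once to cosets of $H$ and to subsets of constant density in them.

By the quantitative form of Linnik's theorem~\cite[Chapter~18]{IK04}, there is an absolute constant $c$ such that, for $n\geq 2$ and $P\ge n^c$, at least $P/(n^c\log P)$ primes $p\le P$ satisfy $p\equiv1\pmod n$. Fields of polynomial size therefore suffice.

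\begin{corollary}[Prime fields of polynomial size]
For every $\eps$ and $\ell$ there are $L$ and $C'$ such that the following holds for all $n\ge2$ and $P\ge n^{C'}$. For all but a $P^{-1/2}$ fraction of the primes $p\le P$ with $p\equiv1\pmod n$, the Reed--Solomon code of any rate $R$ on the subgroup of order $n$ in $\F_p^\times$ is $(1-R-\eps,\ell,L)$-list-recoverable.
\end{corollary}

\paragraph{Characteristic zero and lifting.}
Theorem~\ref{thm:main} combines two results. The first treats the complex numbers.

\begin{theorem}[Constant lists over $\CC$]\label{thm:complex}
For every $\eps>0$ and $\ell\ge1$ there is an $L$ such that, for all $n$, the Reed--Solomon code of any rate $R$ on the $n$th roots of unity in $\CC$ is $(1-R-\eps,\ell,L)$-list-recoverable.
\end{theorem}

The second says that, for almost every prime, all patterns of coincidences among a bounded number of codewords lift to $\CC$ at a small cost in rate.

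\begin{theorem}[Lifting lists]\label{thm:lift}
For every $\eps>0$ and integer $L\geq 2$ there is a $C$ such that, for every $n\ge2$, there is a set $\mathcal B_n$ of primes with product at most $2^{n^C}$ and the following property. Let $\F$ have characteristic outside $\mathcal B_n$, let $\zeta\in\F^\times$ have order $n$, and let $f_1,\dots,f_L\in\F[X]$ be distinct of degree less than $k\le n$. Then there are $\tilde\zeta\in\CC^\times$ of order $n$, an integer $k'\le k+\eps n$, and distinct $\tilde f_1,\dots,\tilde f_L\in\CC[X]$ of degree less than $k'$ such that
\[
f_i(\zeta^m)=f_j(\zeta^m)\quad\Longrightarrow\quad \tilde f_i(\tilde\zeta^m)=\tilde f_j(\tilde\zeta^m)\qquad\text{for all }i,j,m.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L$ from Theorem~\ref{thm:complex} with gap $\eps/2$, and take $\mathcal B_n$ from Theorem~\ref{thm:lift} with parameters $\eps/2$ and $L+1$. Suppose that $L+1$ codewords over $\F$ each use allowed symbols in $k+\eps n$ coordinates. Codewords that share an allowed symbol still share a symbol after lifting. So the lifts each use one of $\ell$ prescribed symbols in at least $k'+\eps n/2$ coordinates, contrary to Theorem~\ref{thm:complex}.
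\end{proof}

\paragraph{What remains open.}
Our proofs use compactness and give no explicit values for $L$ and $C$. They do not identify the exceptional primes, so they certify no particular field used in practice. We do not know whether every prime $p\ge C(\eps)n$ is good. We also leave open the analogous statements for arbitrary evaluation points and for proximity gaps.

\paragraph{Organization.}
Section~\ref{sec:overview} outlines the arguments and their sources. Section~\ref{sec:complex} proves Theorem~\ref{thm:complex}, and Section~\ref{sec:lift} proves Theorem~\ref{thm:lift}. Neither of these two sections uses the other.

\section{Proof overview}\label{sec:overview}

Suppose that each of many polynomials of degree less than $Rn$ agrees with a received word on an $\alpha>R$ fraction of the points. Two of them with the same agreement set would be equal. There are exponentially many agreement sets, so the pigeonhole principle produces such a pair only on a short window of coordinates. Different windows produce different pairs. We need a way to add up the excess zeros of all these pairs.

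\subsection{The complex numbers: counting zeros with entropy}

Write the codewords as real trigonometric polynomials $f_1,\dots,f_L$ sampled at the integers. At a point $z\in\CC$, the numbers $\log|f_i(z)-f_j(z)|$ satisfy the ultrametric inequality up to an additive $\log2$. They therefore arrange the codewords roughly into a tree of clusters. We add up the logarithmic diameters of the clusters, weighting each cluster by the entropy released when it splits. The total weight is $L\log L$, and most of it lies deep in the tree.

The tree changes with $z$, but the subadditivity of entropy shows that each change contributes a term of the right sign. As a result the weighted sum is subharmonic at large scales. Its growth is limited by the degree, so the weighted average density of zeros near the real axis is at most $R$ (Proposition~\ref{prop:upper}). This step is modeled on the potential-theoretic proof of Nevanlinna's second main theorem by Eremenko and Sodin~\cite{ES92}. Entropy inequalities were used for list recovery, in a linear-algebraic setting, in~\cite{BCDZ25}.

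\subsection{From one window to the whole line}

The subharmonicity holds only on windows that are very long in terms of $L$. The pigeonhole principle works only on windows of length about $\log L$. We bridge the two scales by extrapolation. If $f_i-f_j$ has too many zeros on a window, then it is exponentially small on a slightly longer window. There $f_j$ almost meets the received word wherever $f_i$ does, which creates new zeros, and the argument repeats. This mechanism goes back to Szeg\H{o}'s theorem on power series with finitely many distinct coefficients. Borichev, Sodin and Weiss~\cite{BSW18} developed a version for stationary processes.

In the end we color most codewords with boundedly many colors, so that any two of the same color have zeros of density almost $\alpha$ along the whole line. The colors account for a negligible part of the entropy. Hence the weighted average density is almost $\alpha$, a contradiction.

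\subsection{Finite fields: lifting through differential equations}

A fixed pattern of agreements is a linear system over $\Z[\zeta]$. It behaves modulo $p$ as it does over $\CC$ unless $p$ divides the norm of a certain determinant. A union bound over all patterns would exclude exponentially many primes.

We avoid this union bound. The low-degree solutions of the system span a subspace of $\F(X)^L$. If the next solution has noticeably larger degree, we show that the ratios of the Pl\"ucker coordinates of this subspace satisfy differential equations of bounded size over $\F(X^n)$. The proof is a dimension count in which many derivatives gain a divergent harmonic sum. That gain is the one found by Green and Griffiths~\cite{GG80} and Demailly~\cite{Dem11}, and it also underlies the hidden derivatives of~\cite{BCPZZ26}. As in Kopparty's decoder~\cite{Kop15}, a solution is determined by the equation and a few initial values. So the subspace is described by a bounded number of field elements. Whether it lifts is then a question about integer polynomials of polynomial size in a bounded number of variables, and only polynomially many primes can obstruct it.

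\section{Constant lists up to capacity over the complex numbers}\label{sec:complex}

In this section we prove Theorem~\ref{thm:complex}. We write $z=x+\mathrm iy$, and $dx$ denotes Lebesgue measure on the real axis, viewed as a measure on $\CC$. The \textbf{Riesz measure} of a subharmonic function $u\not\equiv-\infty$ is $\mu[u]=\Delta u/2\pi$. Thus $\mu[\log|g|]$ counts the zeros of a holomorphic function $g$, and $\mu[\pi|y|]=dx$. Measures are said to converge if their integrals against continuous functions of compact support converge.

We use two standard facts~\cite[Theorem~4.1.9]{Hor90}. Let $u_t$ be subharmonic on a connected open set and locally uniformly bounded above. By \emph{compactness}, some subsequence either tends to $-\infty$ locally uniformly or converges in $\loc$ to a subharmonic function $u$. In the second case \emph{Hartogs' lemma} gives $\limsup_t\sup_K(u_t-g)\le\sup_K(u-g)$ along the subsequence, for $K$ compact and $g$ continuous. Recall also that an inequality between subharmonic functions holds everywhere if it holds almost everywhere.

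\subsection{An entropy functional on trees}

Let $A$ be a finite set with positive weights $m_i$. For $B\subseteq A$ put $m(B)=\sum_{i\in B}m_i$, and define numbers $c_J$ by M\"obius inversion from
\[
e(B):=\sum_{i\in B}m_i\log\frac{m(B)}{m_i}=\sum_{J\subseteq B}c_J .
\]
Then $c_J$ depends only on the weighted set $J$, and it vanishes for $|J|\le1$. Sums over $J$ will range over sets with $|J|\ge2$. Unless weights are specified they all equal $1$, so that $e([L])=L\log L$.

\begin{definition}[Ultrametrics and the functional $\Phi$]
An \textbf{ultrametric} on $A$ is a symmetric real array $(U_{ij})_{i\ne j}$ with $U_{ij}\le\max(U_{ih},U_{hj})$ for distinct $h,i,j$. We put
\[
U_J=\max_{i\ne j\in J}U_{ij},\qquad \Phi(U)=\sum_{J\subseteq A}c_JU_J .
\]
\end{definition}

The relation $U_{ij}\le\theta$ defines a partition $\mathcal P_\theta$ of $A$. The blocks of all these partitions form a rooted tree of subsets of $A$ whose leaves are the singletons. In any such tree we call the other sets \emph{nodes}. We write $v_i$ for the child of a node $v$ that contains $i$, and $v(J)$ for the smallest node containing $J$. We need three identities.

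First, for any tree and any numbers $a_v$,
\begin{equation}\label{eq:tree}
\sum_Jc_J\,a_{v(J)}=\sum_va_v\sum_{i\in v}m_i\log\frac{m(v)}{m(v_i)} .
\end{equation}
Indeed, the coefficient of $a_v$ on either side is $e(v)$ minus the sum of $e$ over the children of $v$. These coefficients are nonnegative and add up to $e(A)$.

Second, put $e(\mathcal P)=\sum_{B\in\mathcal P}e(B)$. This is $m(A)$ times the conditional entropy of an $m$-random element given its block. For $M\ge\max|U_{ij}|$ we have
\begin{equation}\label{eq:integral}
\Phi(U)=M\,e(A)-\int_{-M}^Me(\mathcal P_\theta)\,d\theta .
\end{equation}
In particular $\Phi$ is monotone on ultrametrics.

Third, let $\bar A$ be a partition of $A$, and give each part $B$ the weight $m(B)$. Let $\bar J$ be the set of parts that meet $J$. If $a_J=\bar a_{\bar J}$ depends only on $\bar J$ whenever $|\bar J|\ge2$, then
\begin{equation}\label{eq:split}
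\sum_{J\subseteq A}c_Ja_J=\sum_{\bar J\subseteq\bar A}c_{\bar J}\,\bar a_{\bar J}+\sum_{B\in\bar A}\sum_{J\subseteq B}c_Ja_J .
\end{equation}
This follows by M\"obius inversion from the chain rule $e(\bigcup\bar J)=e(\bar J)+\sum_{B\in\bar J}e(B)$, in which $\bar J$ is regarded as a weighted set.

\begin{lemma}[Convexity]\label{lem:convex}
Let $U(s)$ be an ultrametric for each $s$ in an open interval, and suppose that each $U_{ij}(s)$ is convex in $s$. Then $\Phi(U(s))$ is convex in $s$.
\end{lemma}

\begin{proof}
Fix $s_0$ and put $U=U(s_0)$. Let $\lambda^+$ be the array of right derivatives at $s_0$, and let $\lambda^-$ be minus the array of left derivatives. Convexity gives $\lambda^++\lambda^-\ge0$ and $U(s_0\pm h)\ge U+h\lambda^\pm$ for $h\ge0$. The ultrametrics form a finite union of closed polyhedral cones, so $U+h\lambda^\pm$ is an ultrametric for small $h$. It follows that $\lambda^\pm$ induces an ultrametric $\lambda_v^\pm$ on the weighted set of children of each node $v$ of $U$. Applying~\eqref{eq:split} at each node, and using monotonicity, we get
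\[
\Phi(U(s_0\pm h))\ge\Phi(U)+h\sum_v\Phi(\lambda_v^\pm)\qquad\text{for small }h\ge0 .
\]

We claim that $\Phi(\lambda_v^+)+\Phi(\lambda_v^-)\ge0$. Let $A_v$ be the set of children, and let $\mathcal P_\theta^\pm$ be its partitions defined by $\lambda_v^\pm$. For all but finitely many $\theta$, two children in a common block of both $\mathcal P^+_\theta$ and $\mathcal P^-_{-\theta}$ would have $\lambda^++\lambda^-<0$. Hence a child is determined by its two blocks. Subadditivity of entropy gives $e(\mathcal P_\theta^+)+e(\mathcal P_{-\theta}^-)\le e(A_v)$, and the claim follows from~\eqref{eq:integral}.

Thus the continuous function $\Phi(U(s))$ has a local supporting line at every point, and so it is convex.
\end{proof}

\begin{lemma}[Key inequality]\label{lem:key}
Let $U_{ij}\not\equiv-\infty$ be subharmonic functions on a disc that satisfy the ultrametric inequality at every point. Then $\sum_Jc_J\,\mu[U_J]\ge0$.
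\end{lemma}

\begin{proof}
The statement is local. On a slightly smaller disc, replace each $U_J$ by
\[
\sup_{|\zeta|\le\sigma}\Bigl(\max\{U_J(z+\zeta),-M\}-\lambda|\zeta|^2\Bigr),
\]
with $\sigma>0$ small. This operation preserves subharmonicity. It is monotone and commutes with maxima, so it preserves the ultrametric inequality. The new functions decrease to the old ones as $\lambda\to\infty$ and then $M\to\infty$, so it suffices to treat them. For large $\lambda$ the constraint on $\zeta$ is inactive, and the new $U_J+\lambda|z|^2$ is locally a supremum of affine functions. We may therefore assume that each $U_J+\lambda|z|^2$ is convex.

By Lemma~\ref{lem:convex}, applied along lines, $\Phi(U(z))+e(A)\lambda|z|^2$ is convex. Hence the singular part of $\Delta\Phi(U(z))$ is nonnegative. For the absolutely continuous part we use Alexandrov's theorem~\cite[Section~6.4]{EG92}: a convex function has a second-order Taylor expansion almost everywhere, and the Hessian in this expansion is the density of the absolutely continuous part of its distributional Hessian. On the set of $z$ at which $U(z)$ has a given tree,~\eqref{eq:tree} writes $\Phi(U(z))$ as a fixed nonnegative combination of the functions $U_v(z)$. At almost every density point of this set, the two sides have the same second-order expansion. Each $U_v$ is subharmonic, so the density of $\Delta\Phi(U(z))$ is nonnegative almost everywhere.
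\end{proof}

We apply this to distinct entire functions $f_i$, $i\in A$. Put
\[
\phi_J=\log\max_{i,j\in J}|f_i-f_j|,\qquad\mu_J=\mu[\phi_J].
\]

\begin{lemma}[Large-scale limits]\label{lem:limit}
Consider a sequence of such families, indexed by $t$. Suppose that $M_t\to\infty$ and that $\mu_J^t/M_t\to\nu_J$ on an open set $\Omega$ for all $J\subseteq A$.
\begin{enumerate}[label=(\alph*)]
\item We have $\sum_Jc_J\nu_J\ge0$.
\item Suppose also that $\Omega=\CC$, that the functions are real on $\RR$, and that $\nu_J=\rho_J\,dx$ for constants $\rho_J$. Then there is a tree on $A$ with $\rho_J=\rho_{v(J)}$ for all $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|A|$, the case $|A|=1$ being empty. Fix a disc with closure in $\Omega$. For (b) take the unit disc. Choose $h_t$ harmonic on the disc so that $\phi_A^t-h_t$ is the logarithmic potential of the restriction of $\mu_A^t$ to it. The functions $u^t_J=(\phi_J^t-h_t)/M_t$ are uniformly bounded above, and $u^t_A$ is bounded in $L^1$. Along a subsequence, each $u_{ij}^t$ tends either to $-\infty$ or to a subharmonic function $U_{ij}$.

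The $u^t_{ij}$ satisfy the ultrametric inequality up to $(\log2)/M_t$. So the condition $u_{ij}^t\to-\infty$ defines a partition $\bar A$ of $A$, and it has at least two parts. For $i,j$ in different parts, $U_{ij}$ depends only on the two parts. These functions satisfy the ultrametric inequality on $\bar A$, and $\nu_J=\mu[U_{\bar J}]$ whenever $|\bar J|\ge2$. Now (a) follows from~\eqref{eq:split}, Lemma~\ref{lem:key} and the induction hypothesis.

In case (b), the functions $U_{\bar J}$ are even in $y$ and harmonic on the upper half-disc. Take the tree on $\bar A$ defined by the ultrametric $U(\mathrm i/2)$. The nonnegative harmonic function $U_{v(\bar J)}-U_{\bar J}$ vanishes at $\mathrm i/2$. It therefore vanishes on the upper half-disc, and by symmetry on the lower one. So $U_{v(\bar J)}$ and $U_{\bar J}$ have the same Riesz measure. Attach to the leaves of this tree the trees that the induction hypothesis gives for the parts.
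\end{proof}

\begin{corollary}\label{cor:local}
Let $\Omega$ be a bounded open set, let $\chi\ge0$ be continuous with compact support in $\Omega$, and let $\kappa>0$. There is a constant $C=C(\Omega,\chi,\kappa,L)$ such that any $L$ distinct entire functions satisfy
\[
\sum_Jc_J\int\chi\,d\mu_J\ge-\kappa\sum_J\mu_J(\Omega)-C .
\]
\end{corollary}

\begin{proof}
Otherwise there is a family violating the inequality for each $C=t$. Then $M_t=\sum_J\mu_J^t(\Omega)$ tends to infinity, and a subsequential limit of the measures $\mu_J^t/M_t$ contradicts Lemma~\ref{lem:limit}(a).
\end{proof}

\subsection{A stationary limit and the upper bound}

From now on, suppose that Theorem~\ref{thm:complex} fails for some $\eps$ and $\ell$. Then for each $t$ there are $n=n_t$, $k=k_t\le n$, and $t+1$ distinct polynomials of degree less than $k$, each of which uses allowed symbols in at least $k+\eps n$ coordinates.

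Replace each polynomial $f$ by the entire function whose value at real $x$ is
\[
\Re\bigl(\theta X^{-\lfloor k/2\rfloor}f(X)\bigr),\qquad X=e^{2\pi\mathrm ix/n}.
\]
For $\theta\in\CC$ outside finitely many lines, these functions are distinct. We obtain real trigonometric polynomials $f_0^t,\dots,f_t^t$ of period $n$ and degree at most $k/2$. The allowed symbols become real numbers $\xi_s^t$ indexed periodically by $s=(m,c)\in\Z\times[\ell]$, and we say that $s$ lies \emph{over} $m$. For each $i$ there is a periodic set $S_i^t\subseteq\Z\times[\ell]$ with $f_i^t(m)=\xi_s^t$ for $s=(m,c)\in S^t_i$. It has at most one element over each integer and at least $k+\eps n$ elements per period.

The horizontal mean of $\phi_J^t$ has slope $\pm2\pi d_J/n$ at $y=\pm\infty$, where $d_J=\max_{i\neq j\in J}\deg(f_i^t-f_j^t)$. So $\mu_J^t$ has mass $2d_J\le k$ per period. Since the degrees form an ultrametric,~\eqref{eq:tree} gives
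\begin{equation}\label{eq:total}
\sum_{J\subseteq[L]}c_J\,\mu_J^t\bigl([0,n)\times\RR\bigr)\le kL\log L .
\end{equation}

Now randomize the configuration: translate it by a uniform integer modulo $n$, and permute the indices uniformly. Fix a nonprincipal ultrafilter on the values of $t$, and write $\lim_t$ for limits along it. Our probability space is the ultraproduct of these finite spaces with its Loeb measure~\cite{Loe75}. A sample point is a sequence of configurations. If $Y_t$ is a random variable at stage $t$, then $\lim_tY_t$ is measurable. If $Y_t\ge0$, then $\E\lim_tY_t\le\lim_t\E Y_t$, with equality when the $Y_t$ are uniformly bounded. Integer translations and transpositions of the indices $0,1,2,\dots$ preserve the measure.

Put $R=\lim_tk_t/n_t$. Almost surely, the limits $\mu_J=\lim_t\mu_J^t$ and $S_i=\lim_tS_i^t$ exist for all $i$ and all finite $J$, and $\mu_J$ is locally finite. The measure $\mu_J$ is stationary, with $\E\mu_J([0,1)\times\RR)\le R$. Let $\mu_J^{(r)}(E)=\mu_J(rE)/r$. Apply the ergodic theorem to the masses of $[0,1)\times\RR$ and of the sets $[0,1)\times[-Y,Y]$. It shows that almost surely
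\[
\mu_J^{(r)}\longrightarrow\rho_J\,dx\qquad(r\to\infty),
\]
where $\rho_J\ge0$ is random and $\E\rho_J=\E\mu_J([0,1)\times\RR)$. Likewise $S_i$ has a density $\alpha_i\in[0,1]$ per unit length, the same in both directions, and $\E\alpha_i\ge R+\eps$.

For a fixed sample point, the measures $\rho_J\,dx$ are also limits of $1/r$ times the Riesz measures for the functions $f_i^t(rz)$, along a suitable diagonal sequence $t=t(r)$. Lemma~\ref{lem:limit}(b) therefore shows that almost surely
\begin{equation}\label{eq:rhotree}
\text{every finite set of indices carries a tree with }\rho_J=\rho_{v(J)}\text{ for all its subsets }J.
\end{equation}

\begin{prop}[Upper bound]\label{prop:upper}
For every $L\geq 2$, we have $\E\sum_{J\subseteq[L]}c_J\rho_J\le RL\log L$.
\end{prop}

\begin{proof}
Put $\nu^t=\sum_Jc_J\mu_J^t$ and $\omega^t=\sum_J\mu_J^t$. For a measure $\mu$ of period $n$, let $\bar\mu(E)=\mu([0,n)\times E)/n$. Then $\bar\omega^t(\RR)\le2^L$. Let $\psi(x)=\max(0,1-|x|)$ and $\eta(y)=\min(1,\max(0,2-|y|))$. For an integer $r\ge1$ we have $\sum_{m\in\Z}\psi((x-m)/r)=r$. So the mean of $r^{-1}\int\psi(x/r)g(y)\,d\mu$ over the integer translates of $\mu$ is $\int g\,d\bar\mu$.

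Fix $\kappa>0$. Apply Corollary~\ref{cor:local} to the functions $f_i^t(rz)$, with $\chi=\psi(x)(\eta(y/2)-\eta(y))$ and $\Omega=\{|x|<2,\ 1/2<|y|<5\}$. Averaging over translates gives
\[
\int\bigl(\eta(y/2r)-\eta(y/r)\bigr)\,d\bar\nu^t\ge-4\kappa\,\bar\omega^t\{r/2<|y|<5r\}-C/r .
\]
Sum this over the scales $r,2r,4r,\dots$ and use~\eqref{eq:total}. For $Y_t=r^{-1}\int\psi(x/r)\eta(y/r)\,d\nu^t$, we obtain
\[
\E Y_t\le(k_t/n_t)L\log L+O_L(\kappa)+O_{L,\kappa}(1/r).
\]

A second application of Corollary~\ref{cor:local} shows that $Y_t+\kappa r^{-1}\omega^t\{|x|<2r,\ |y|<3r\}+C'/r\ge0$. The middle term is nonnegative and has mean $O_L(\kappa)$. We may therefore pass to the limit in $t$, and get
\[
\sum_Jc_J\,\E\int_{0\le x<1}\eta(y/r)\,d\mu_J=\E\lim_tY_t\le RL\log L+O_L(\kappa)+O_{L,\kappa}(1/r).
\]
Let $r\to\infty$, using monotone convergence for each $J$, and then let $\kappa\to0$.
\end{proof}

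\subsection{Propagating agreements}

Put $\delta=\eps/4$, and call $\beta_i=\delta\lfloor\alpha_i/\delta\rfloor$ the \textbf{level} of $i$. We define a random graph on the indices, whose edges are the pairs with too few zeros:
\[
i\sim j\quad\text{if}\quad\beta_i=\beta_j\ \text{ and }\ \rho_{ij}\le\beta_i-\delta .
\]
Our aim is to color most of this graph properly with boundedly many colors. All statements about the limit below hold almost surely.

Call finite sets $J$ and $J'$ \textbf{comparable} if $\lim_t(\phi_J^t-\phi_{J'}^t)$ exists in $\loc(\CC)$. This is an equivalence relation, and the limit has Laplacian $2\pi(\mu_J-\mu_{J'})$. Call $J$ \textbf{negligible} against $J'$ if the difference tends to $-\infty$ locally in measure. If $J\subseteq J'$, then one of these two cases holds. To see this, normalize $\phi_{J'}^t$ on any disc as in Lemma~\ref{lem:limit}, now with $M_t=1$, and apply compactness to $\phi^t_J$.

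By the triangle inequality, the edges of a spanning tree of $J'$ cannot all be negligible against $J'$. In particular, if two pairs share an index, then either they are comparable or one is negligible against the other.

\begin{lemma}[Few sizes at each vertex]\label{lem:ladder}
The edges at any index $a$ fall into at most $\ell/\delta$ comparability classes.
\end{lemma}

\begin{proof}
Take edges $\{a,j_1\},\dots,\{a,j_q\}$ from different classes, ordered so that each is negligible against the later ones. For $g<h$, the ratio $(f^t_{j_h}-f^t_{j_g})/(f^t_{j_h}-f^t_a)$ tends to $1$ locally in measure. Hence $\mu_{j_gj_h}=\mu_{aj_h}$. Every element of $S_{j_h}\cap S_{j_g}$ therefore lies over an atom of $\mu_{aj_h}$ of mass at least $1$. So the part of $S_{j_h}$ covered by the earlier sets has upper density at most $\rho_{aj_h}\le\alpha_{j_h}-\delta$. Each set thus adds density at least $\delta$ to the union, while $\Z\times[\ell]$ has density $\ell$.
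\end{proof}

The next lemma says that excess zeros on an interval force smallness on a larger one.

\begin{lemma}[Extrapolation]\label{lem:extra}
There is a $\tau\in(0,\delta)$ such that the following holds for every multiple $\beta\in[\delta,1]$ of $\delta$. Let $u$ be subharmonic on $|z|<3$. Suppose that $u\le\pi(\beta-\delta)|y|+\tau$ and that $\mu[u](I)\ge\beta|I|-\tau$ for every closed interval $I\subseteq[-1,1]$. Then $u\le-\tau$ within distance $\tau$ of $[-1,1]$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\beta$ fixed and $\tau\to0$. Compactness and Hartogs' lemma give a subharmonic $u\le\pi(\beta-\delta)|y|$ with $\mu[u]\ge\beta\,dx$ on $[-1,1]$, and with $u(x_0)\ge0$ for some $x_0\in[-1,1]$. Consider the continuous function
\[
g(z)=\pi\beta|y|-\tfrac{\pi\delta}{2}\Re\sqrt{1-z^2},
\]
where the square root has nonnegative real part. Let $\Omega$ be the disc $|z|<2$ with the real points $|x|\ge1$ removed. Then $u-g$ is subharmonic on $\Omega$. On the two slits, $u\le0=g$. On the circle $|z|=2$, write $z=\cosh(a+\mathrm ib)$ with $a>0$. Then $\sinh^2a\ge3$ and $\Re\sqrt{1-z^2}=|y|\coth a\le2|y|$, so again $u\le g$. The maximum principle gives $u\le g$ on the disc.

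The mean of $g$ on a small circle of radius $s$ about $x_0$ is at most $\pi s-c\sqrt s$ for some $c>0$. This is negative for small $s$, so $u(x_0)<0$, a contradiction.
\end{proof}

Fix this $\tau$. A \textbf{scale} is a number $r\ge2/\tau$ that is an integer power of $1+\tau/2$. Write $\langle g\rangle_{z,s}$ for the mean of $g$ on the disc with center $z$ and radius $s$. For $|z|<4$ put
\[
V_{J,r}(z)=\pi\rho_J|y|+\int_{|\zeta|<4}\log|z-\zeta|\;d\bigl(\mu_J^{(r)}-\rho_J\,dx\bigr)(\zeta).
\]
This function is subharmonic with Riesz measure $\mu_J^{(r)}$, and it tends to $\pi\rho_J|y|$ in $L^1$. Moreover, as $r\to\infty$,
\begin{equation}\label{eq:V}
V_{J,r}\le\pi\rho_J|y|+o(1)\ \text{ on }|z|\le3,\qquad\frac1r\sum_{|m|\le2r}\bigl|\langle V_{J,r}\rangle_{m/r,1/r}\bigr|\to0 .
\end{equation}
The first statement is Hartogs' lemma. Given the first, it suffices to prove the second without the absolute values. That follows from the convergence of $\mu_J^{(r)}$, because the Riemann sums $r^{-1}\sum_m\langle\log|\cdot-\zeta|\rangle_{m/r,1/r}$ converge, uniformly in $|\zeta|\leq 4$, to the continuous function $\int_{-2}^2\log|x-\zeta|\,dx$.

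We measure sizes against a fixed pair of codewords. For distinct $i,a,b$, call $(a,b)$ a \textbf{reference} for $i$ if $i\sim a\sim b$ and $\{i,a,b\}$ is comparable to $\{a,b\}$. In this case put, for $s=(m,c)$,
\[
w_i=\lim_t(\phi^t_{iab}-\phi^t_{ab})\ge0,\qquad d_i(s)=\lim_t\Bigl(\langle\phi^t_{ab}\rangle_{m,1}-\log|f_i^t(m)-\xi_s^t|\Bigr)\in[-\infty,\infty].
\]
Thus $d_i(s)$ records how close $f_i$ comes to the allowed symbol $\xi_s$.

\begin{lemma}[Regularity]\label{lem:reg}
If $(a,b)$ is a reference for $i$, then the following hold at all sufficiently large scales $r$.
\begin{enumerate}[label=(R\arabic*)]
\item For every closed interval $I\subseteq[-1,1]$, the set $S_i$ has at least $(\beta_i|I|-\tau/2)r$ elements over $rI$.
\item We have $V_{ab,r}(z)+w_i(rz)/r\le\pi(\beta_i-\delta)|y|+\tau/2$ almost everywhere on $|z|<3$.
\item At most $\tau r/2$ points $s=(m,c)$ with $|m|\le2r$ satisfy $\langle V_{ab,r}\rangle_{m/r,1/r}<-\tau/2$ or $\tau r/2\le d_i(s)<\infty$.
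\end{enumerate}
\end{lemma}

\begin{proof}
Property (R1) holds because $S_i$ has density $\alpha_i\ge\beta_i$. Next, in any stationary sequence of extended real numbers, the density of the terms in $[M,\infty)$ tends to $0$ almost surely as $M\to\infty$. This follows from the ergodic theorem. Together with~\eqref{eq:V}, it gives (R3).

For (R2), consider $g_r(z)=V_{ab,r}(z)+w_i(rz)/r-V_{iab,r}(z)$. Its Laplacian vanishes on $|z|<4$, so we may regard it as a harmonic function, and it is even in $y$. Since $w_i\ge0$, its negative part is bounded in $L^1$. Hence the $g_r$ are locally uniformly bounded below.

The means $\langle w_i\rangle_{m,1}$ form a stationary sequence of finite numbers. By the observation above and~\eqref{eq:V}, we have $g_r(m/r)=o(1)$ for all but $o(r)$ of the integers $|m|\le2r$. Harnack's inequality now shows that the $g_r$ are locally bounded, and every subsequential limit vanishes on $[-2,2]$. A harmonic function that is even in $y$ and vanishes on a real interval is zero. So $g_r\to0$ uniformly on $|z|\le3$.

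Finally,~\eqref{eq:rhotree} shows that $\rho_{iab}$ equals $\rho_{ia}$ or $\rho_{ab}$, so it is at most $\beta_i-\delta$. Now apply~\eqref{eq:V} to $V_{iab,r}$.
\end{proof}

\begin{lemma}[Propagation]\label{lem:prop}
Let $(a,b)$ be a reference for two distinct indices $i$ and $j$. Suppose that both satisfy (R1)--(R3) from some scale $r_0$ on. If $\{i,j\}$ is comparable to $\{a,b\}$, and $S_i$ and $S_j$ coincide over $[-r_0,r_0]$, then $i\not\sim j$.
\end{lemma}

\begin{proof}
All four indices have the same level $\beta\geq\delta$. Let $w=\lim_t(\phi_{ij}^t-\phi_{ab}^t)$, so that $w\le\max(w_i,w_j)+\log2$. Let $Z$ be the set of integers that are atoms of $\mu_{ij}$. Each has mass at least $1$. For $s=(m,c)\in S_i$ we have $f_i^t(m)=\xi_s^t$, and therefore
\[
d_j(s)=-\langle w\rangle_{m,1}+\lim_t\bigl(\langle\phi_{ij}^t\rangle_{m,1}-\phi_{ij}^t(m)\bigr).
\]
The last term is nonnegative. The number of zeros of $f_i^t-f_j^t$ near $m$ is bounded along the ultrafilter. So by Jensen's formula, this term is infinite only if one of these zeros tends to $m$. Thus, for $s=(m,c)\in S_i$,
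\begin{equation}\label{eq:depth}
d_j(s)\ge-\langle w\rangle_{m,1},\qquad\text{and}\qquad d_j(s)=\infty\ \Longrightarrow\ m\in Z .
\end{equation}

Call a scale $r$ \emph{good} if at most $\tau r/2$ elements of $S_i$ lie over $[-r,r]\setminus Z$. The scale $r_0$ is good, since $S_i$ and $S_j$ coincide there. Suppose that $r\ge r_0$ is good. The function $u(z)=V_{ab,r}(z)+w(rz)/r$ agrees almost everywhere with a subharmonic function whose Riesz measure is $\mu_{ij}^{(r)}$. By (R1) and (R2), it satisfies the hypotheses of Lemma~\ref{lem:extra}. So $\langle u\rangle_{m/r,1/r}\le-\tau$ for all $|m|\le(1+\tau/2)r$.

Let $s\in S_i$ lie over such an $m$, and suppose that it is not one of the points excluded by (R3) for $j$. Then $\langle w\rangle_{m,1}\le-\tau r/2$. By~\eqref{eq:depth} we get $d_j(s)\ge\tau r/2$, hence $d_j(s)=\infty$, hence $m\in Z$. So the next scale is good too.

All scales from $r_0$ on are therefore good, and $\rho_{ij}\ge\alpha_i-\tau/4>\beta-\delta$.
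\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Given integers $K\le K'$ and a scale $r_0$, call an index $i\notin[K']$ \emph{tame} if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item Every edge at $i$ is comparable to an edge $\{i,a\}$ with $a\in[K]$.
\item Every edge at an index $a\in[K]$ is comparable to an edge $\{a,b\}$ with $b\in[K']$.
\item For every reference $(a,b)\in[K]\times[K']$ for $i$, properties (R1)--(R3) hold at all scales $r\ge r_0$.
\end{enumerate}
By Lemmas~\ref{lem:ladder} and~\ref{lem:reg}, we can choose $K$, then $K'$, then $r_0$ so that the index $0$ is tame with probability at least $1-\delta$. By symmetry the same holds for every $i>K'$.

Color each tame index $i>K'$ by its level, its set of neighbors in $[K]$, and the part of $S_i$ over $[-r_0,r_0]$. The number $Q$ of possible colors is finite.

We claim that this coloring is proper. Suppose that $i\sim j$ have the same color. By (T1) and (T2), there are edges $\{i,a\}$ and $\{a,b\}$ comparable to $\{i,j\}$, with $a\in[K]$ and $b\in[K']$. These three edges form a spanning tree of $\{i,j,a,b\}$, so they are comparable to that set. So are $\{i,a,b\}$ and $\{j,a,b\}$. The colors show that $j\sim a$. Thus $(a,b)$ is a reference for both $i$ and $j$, and Lemma~\ref{lem:prop} gives $i\not\sim j$. This proves the claim.

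Now let $L>K'$, and take the tree on $[L]$ from~\eqref{eq:rhotree}. By~\eqref{eq:tree},
\begin{equation}\label{eq:final}
\sum_{J\subseteq[L]}c_J\rho_J=\sum_{i=1}^L\sum_{v\ni i}\rho_v\log\frac{|v|}{|v_i|},
\end{equation}
and all terms on the right are nonnegative. Let $G\subseteq[L]$ be a color class of level $\beta$. Say that a node \emph{splits} $G$ if at least two of its children meet $G$. Such a node has $\rho_v=\rho_{ij}>\beta-\delta$ for some $i,j\in G$. For $i\in G$, let $q_i$ be the product of $|v_i|/|v|$ over the nodes $v\ni i$ that split $G$. Induction on the tree gives $\sum_{i\in G}q_i\le1$. Hence
\[
\sum_{i\in G}\log(1/q_i)\ge|G|\log|G|\ge|G|\log L-L .
\]
Summing over the colors, we see that~\eqref{eq:final} is at least
\[
\log L\sum_{\substack{K'<i\le L\\ i\text{ tame}}}(\alpha_i-2\delta)-QL .
\]
The expectation of this quantity is at least $(L-K')(R+\eps-3\delta)\log L-QL$. Since $\eps-3\delta>0$, this contradicts Proposition~\ref{prop:upper} for large $L$.
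\end{proof}

\section{Lifting lists from finite fields}\label{sec:lift}

In this section we prove Theorem~\ref{thm:lift}. Let $\F$ be an algebraically closed field of characteristic $p\nmid n$, and let $H$ be its group of $n$th roots of unity. Put $T=X^n$ and $\vartheta=X\frac{d}{dX}$. The degree of a rational function is the degree of its numerator minus that of its denominator. The degree of a vector is the largest degree of an entry.

Every submodule of $\F[X]^N$ of rank $N$ has a \textbf{reduced basis} $F_1,\dots,F_N$, that is, a basis whose leading coefficient vectors are linearly independent. We order it so that the degrees satisfy $k_1\le\dots\le k_N$. Then $\deg\sum_\nu a_\nu F_\nu=\max_\nu(\deg a_\nu+k_\nu)$, and the determinant of the basis has degree $\sum_\nu k_\nu$.

\subsection{Differential equations of bounded size}

Fix integers $N\geq 2$ and $e\ge1$, and a finite set $\Sigma$ of matrices of the form
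\[
\operatorname{diag}\bigl((T-1)^{-e_1},\dots,(T-1)^{-e_N}\bigr)\,P,\qquad P\in\mathrm{GL}_N(\Z),\quad0\le e_\nu\le e .
\]
Assign to each $s\in H$ a \emph{type} $\sigma_s\in\Sigma$. The corresponding \textbf{$\Sigma$-module} is the set of $F\in\F[X]^N$ such that $\sigma_sF$ is regular at $s$ for every $s\in H$.

\begin{prop}[A degree gap forces a differential equation]\label{prop:ode}
For every $\Sigma$ and $\gamma>0$ there is a $B$ with the following property. Let $p>B$, and let $F_1,\dots,F_N$ be a reduced basis of a $\Sigma$-module with $k_2-k_1\ge\gamma n$. Then every ratio $g$ of two entries of $F_1$, with nonzero denominator, satisfies
\[
Q(X^n,g,\vartheta g,\dots,\vartheta^Bg)=0
\]
for some nonzero polynomial $Q$ over $\F$ of total degree at most $B$.
\end{prop}

\begin{proof}
Let $\mathbf F$ be the matrix with columns $F_\nu$, and let $G=\mathbf F^{-1}$. The module contains $(T-1)^e\F[X]^N$. So $k_N\le en$, and $(T-1)^eG$ has polynomial entries. By Cramer's rule, row $\nu$ of $G$ has degree at most $-k_\nu$. At a point of type $\sigma$, both $\sigma\mathbf F$ and its inverse $G\sigma^{-1}$ are regular.

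Suppose that there is a counterexample for each $B$, and take a nonprincipal ultraproduct. The fields $\F$ give a field $\Bbbk$ of characteristic zero, and the fields $\F(X)$ give a field $\K$. The derivation $D=\vartheta/n$ acts on $\K$ and preserves $K_0=\Bbbk(T)$. By assumption, $g,Dg,D^2g,\dots$ are algebraically independent over $K_0$.

Adjoin indeterminates $\lambda_0,\lambda_1,\dots$ with $D\lambda_j=\lambda_{j+1}$. When we speak of the poles or the degree of an element of $\K[\lambda_0,\lambda_1,\dots]$, we mean those of the rational functions that represent its coefficients. Put
\[
F=\lambda_0F_1,\qquad Y_j=G\,D^jF\quad(j\ge0).
\]
The entries $Y_{j,\nu}$ have no poles at finite points outside $H$. Since $D$ does not increase degrees,
\begin{equation}\label{eq:gain}
\deg Y_{j,1}\le0,\qquad\deg Y_{j,\nu}\le-\gamma n\quad(\nu\ge2).
\end{equation}
Let $E_j$ be the field generated over $K_0$ by the entries of $\mathbf F,Y_0,\dots,Y_j$, and let $E=\bigcup_jE_j$.

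\begin{claim}[Free variables]\label{claim:free}
There are integers $j_1,\kappa\geq 1$, a set $\mathcal N\subseteq[N]$ with $|\mathcal N|\ge2$, and a finitely generated $K_0$-algebra $A_0\subseteq E_{j_1}$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The elements $Z_{j,\nu}=Y_{j_1+j,\nu}$, for $j\ge1$ and $\nu\in\mathcal N$, are algebraically independent over $E_{j_1}$.
\item The entries of $\mathbf F,Y_0,\dots,Y_{j_1}$ are among the generators of $A_0$. The entries of $G$ are polynomials of degree at most $\kappa$ in the generators.
\item Put $C=4\kappa+e$. Give the generators of $A_0$ weight $1$, and give $Z_{j,\nu}$ weight $w_j=Cj-\kappa$. Then for $j\ge1$, each entry of $Y_{j_1+j}$ is a polynomial over $K_0$ of weight at most $Cj$ in the generators and the $Z_{j',\nu}$ with $j'\le j$.
\end{enumerate}
\end{claim}

\begin{claimproof}
The subfield of $E$ generated over $K_0$ by the entries of all $D^jF$ is preserved by $D$. As the characteristic is zero, the restriction of $D$ to this subfield extends to a derivation $D'$ of $E$ into itself. It may differ from $D$ on $\mathbf F$. With $\Theta=-(D'G)\mathbf F$, we have
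\begin{equation}\label{eq:rec}
Y_{j+1}=D'Y_j+\Theta Y_j .
\end{equation}
Choose $j_0$ so that $D'\mathbf F$ has entries in $E_{j_0}$. Then $D'E_j\subseteq E_{j+1}$ for $j\ge j_0$.

Let $j>j_0$, and suppose that $(Y_{j,\nu})_{\nu\in\mathcal N}$ is a transcendence basis of $E_j/E_{j-1}$. Apply $D'$ to the minimal equations of the other entries of $Y_j$. This shows that every entry of $Y_{j+1}$ is an affine function of $(Y_{j+1,\nu})_{\nu\in\mathcal N}$ with coefficients in $E_j$. Choose $j_1>j_0$ so that $E_{j_1}/E_{j_1-1}$ has the least possible transcendence degree, and choose $\mathcal N$ for this extension. By induction, the same $\mathcal N$ gives a transcendence basis for every $j\ge j_1$. This proves (i). The field $E_j$ contains the first $j$ derivatives of $g$ and of a nonzero entry of $F$, and these are algebraically independent over $K_0$. Letting $j\to\infty$ gives $|\mathcal N|\ge2$.

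Let $A_0=K_0[\mathbf F,Y_0,\dots,Y_{j_1},1/\Delta]$, where $\Delta$ is a common denominator chosen as follows. The entries of $G$ and $\Theta$ should lie in $A_0$. The entries of $Y_{j_1+1}$, and $D'$ of each generator, should be affine in the $Z_{1,\nu}$ with coefficients in $A_0$. For the generator $1/\Delta$ the last property follows from the others. Let $\kappa$ bound the degrees, in the generators, of these finitely many elements of $A_0$. This gives (ii).

The entries of $Y_{j_1+1}$, and $D'$ of each generator, have weight at most $\kappa+w_1=C$. Suppose that (iii) holds up to $j$. For $j'\le j$, equation~\eqref{eq:rec} shows that $D'Z_{j',\nu}$ has weight at most $\max(w_{j'+1},Cj'+\kappa)=w_{j'}+C$. So $D'$ raises the weight of the entries of $Y_{j_1+j}$ by at most $C$. Then~\eqref{eq:rec} gives (iii) for $j+1$.
\end{claimproof}

Fix a large integer $J$. Let $\mathcal R(W)$ be the $K_0$-span of the monomials of weight at most $W$ in the generators of $A_0$ and the $Z_{j,\nu}$ with $j\le J$. For $\sigma\in\Sigma$, let $\Lambda_\sigma(W)$ be the set of elements of $\mathcal R(W)\cap\K[\lambda_0,\lambda_1,\dots]$ that are regular at all points of type $\sigma$. It is a module over the local ring of $\Bbbk[T]$ at $T=1$, and $\Lambda_\sigma(W)\Lambda_\sigma(W')\subseteq\Lambda_\sigma(W+W')$.

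\begin{claim}[Polar parts have smaller weight]\label{claim:polar}
For $j\le J$, we have $Z_{j,\nu}\in\Lambda_\sigma(w_j)+(T-1)^{-e}\Lambda_\sigma(w_j-e)$.
\end{claim}

\begin{claimproof}
Put $m=j_1+j$. The Leibniz rule, applied to $F=\sigma^{-1}\cdot\sigma F$, gives
\[
Y_m=G\sigma^{-1}D^m(\sigma F)+G\sum_{a=1}^m\binom maD^a(\sigma^{-1})\,D^{m-a}(\sigma F).
\]
The first term is regular at the points of type $\sigma$, and so is $(T-1)^e$ times the second. Each entry of the second term is a $K_0$-linear combination of products of an entry of $G$, an entry of $\mathbf F$, and an entry of some $Y_{m'}$ with $m'<m$. Its weight is therefore at most $3\kappa+C(j-1)=w_j-e$. By subtraction, entry $\nu$ of the first term has weight at most $w_j$.
\end{claimproof}

We now count dimensions. Choose a transcendence basis of $E_{j_1}/K_0$ among the entries of $\mathbf F,Y_0,\dots,Y_{j_1}$. Multiply its members by $(T-1)^e$ to obtain $b_1,\dots,b_q$. These have weight $1$, no finite poles, and degree at most $2en$. Let $M(W)$ be the number of monomials of weight at most $W$ in the $d=q+J|\mathcal N|$ algebraically independent elements $b_i$ and $Z_{j,\nu}$. The algebra $A_0$ has dimension $q$, so its Hilbert function is at most $C_1\binom{w+q}q$ for some constant $C_1$. Hence
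\[
\dim_{K_0}\mathcal R(W)\le C_1M(W),\qquad\text{with $C_1$ independent of $J$.}
\]

Fix $\nu_0\in\mathcal N$ with $\nu_0\ge2$. For a monomial $\mathfrak m$ counted by $M(W)$, let $z(\mathfrak m)$ be its total degree in the $Z_{j,\nu_0}$, and let $b(\mathfrak m)$ be its total degree in the $b_i$. Let $\mathcal Q$ be the $\Bbbk$-span of the elements
\[
T^i\mathfrak m,\qquad0\le i<\gamma z(\mathfrak m)-2e\,b(\mathfrak m).
\]
These elements are linearly independent, and by~\eqref{eq:gain} they have negative degree. As $W\to\infty$, the mean exponent of a variable of weight $w$ is asymptotic to $W/((d+1)w)$. Therefore
\begin{equation}\label{eq:unknowns}
\dim_\Bbbk\mathcal Q\ge\Bigl(\gamma\sum_{j=1}^J\frac1{w_j}-2eq-o(1)\Bigr)\frac{WM(W)}{d+1}.
\end{equation}

By Claim~\ref{claim:polar}, $\mathcal Q$ lies in $\sum_{a\ge0}(T-1)^{-a}\Lambda_\sigma(W-a)$. Modulo the earlier summands, summand $a\ge1$ is a quotient of $\Lambda_\sigma(W-a)/(T-1)\Lambda_\sigma(W-a)$. The dimension of this space over $\Bbbk$ is at most $\dim_{K_0}\mathcal R(W-a)$. So regularity on all of $H$ imposes at most
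\begin{equation}\label{eq:constraints}
|\Sigma|\,C_1\sum_{a\ge1}M(W-a)=\bigl(|\Sigma|\,C_1+o(1)\bigr)\frac{WM(W)}{d+1}
\end{equation}
linear conditions on $\mathcal Q$.

The sum $\sum_j1/w_j$ diverges. So we can choose $J$, and then $W$, so that~\eqref{eq:unknowns} exceeds~\eqref{eq:constraints}. We obtain a nonzero element of $\mathcal Q$ whose coefficients have no finite poles and have negative degree. Such rational functions are zero, a contradiction.
\end{proof}

\subsection{Lifting outside a small set of primes}

The \textbf{size} of an integer polynomial is the larger of its degree and the logarithm of the sum of the absolute values of its coefficients. We say that a point over $\overline{\F}_p$ \textbf{lifts} if it is the reduction of a point over a complete discrete valuation ring $\mathcal O$ of characteristic zero with residue field $\overline{\F}_p$.

\begin{lemma}[Few primes obstruct lifting]\label{lem:primes}
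Consider any system of integer polynomials in $b$ variables, each of size at most an integer $S\ge1$. There is a set of primes, with $\sum\log p=O_b(S^{b+1})$, outside which every solution over $\overline{\F}_p$ lifts to a solution.
\end{lemma}

\begin{proof}
A solution lifts if it lies on an irreducible component of the zero locus that dominates $\operatorname{Spec}\Z$. Indeed, this component is flat. After base change to the Witt vectors, we can cut it by a system of parameters of the special fiber at the point, and normalize a branch of the result. It therefore suffices to bound the primes that lie under vertical components.

Homogenize the polynomials to degree $S$. We use the Faltings height $h$ of cycles on $\PP^b_\Z$ for the Fubini--Study metric~\cite[Section~3.2]{BGS94}. It is additive and is nonnegative on effective cycles. It is at least $\log p$ on an integral subscheme of the fiber over $p$. If $Z$ is integral and horizontal, and one of our polynomials $P$ does not vanish on $Z$, then the arithmetic B\'ezout inequality gives
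\[
h(Z\cdot\operatorname{div}P)\le S\,h(Z)+S\deg Z_{\mathbb Q}.
\]

Start with $Z_0=\PP^b_\Z$. Given $Z_j$, discard its components that lie in the zero locus. Intersect each remaining component with a polynomial of the system that does not vanish on it. Record the primes under the vertical components of the result, and let $Z_{j+1}$ be its horizontal part. The process ends after at most $b+1$ steps. We have $\deg Z_j\le S^j$ and $h(Z_j)=O_b(S^j)$, so the recorded primes satisfy $\sum\log p=O_b(S^{b+1})$.

A vertical component of the zero locus is never contained in a discarded component. So it survives each step until it lies in a vertical component of an intersection, and its prime is recorded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Implied constants depend only on $L$ and $\eps$. For $s\in H$, let $\Pi_s$ be the partition of $[L]$ according to the values $f_i(s)$. For a partition $\Pi$, let $V_\Pi$ be the space of vectors that are constant on its blocks. The conditions $(f_i(s))_i\in V_{\Pi_s}$ are linear in the coefficients of the $f_i$, and they are defined over the field generated by $\zeta$. Their solution space lies in none of the subspaces $f_i=f_j$. Hence there is a solution with distinct entries over the algebraic closure of the prime field. This settles characteristic zero, and otherwise lets us assume that $\F=\overline{\F}_p$, keeping the same partitions $\Pi_s$.

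\medskip\noindent\textbf{Finding a gap.}
Let $\mathcal E$ be the module of $F\in\F[X]^L$ with $F(s)\in V_{\Pi_s}$ for all $s\in H$. Take a reduced basis $F_1,\dots,F_L$ with degrees $k_1\le\dots\le k_L\le n$. Put $k_{L+1}=\infty$ and $\gamma=\eps/L$. The vector $f=(f_1,\dots,f_L)$ is a combination of the basis vectors of degree less than $k$. Let $r_0\geq 1$ be their number, and let $r\ge r_0$ be least with $k_{r+1}-k_r\ge\gamma n$. Then
\[
k':=\max(k,k_r+1)\le k+\eps n .
\]

Let $\mathbf p$ be $F_1\wedge\dots\wedge F_r$ divided by the greatest common divisor of its $N=\binom Lr$ entries, and let $h\le Ln$ be its degree. Fix a nonzero entry $\mathbf p_{I_0}$, and put $g_I=\mathbf p_I/\mathbf p_{I_0}$.

Near $s\in H$, the module $\mathcal E$ is spanned by a basis of $\Z^L$ adapted to $V_{\Pi_s}$, with the vectors outside $V_{\Pi_s}$ multiplied by $T-1$. So for $r<L$, the exterior power $\bigwedge^r\mathcal E$ is a $\Sigma$-module, for a set $\Sigma$ that depends only on $L$ and $r$. The wedges of the $F_\nu$ form a reduced basis of it, and their two smallest degrees differ by $k_{r+1}-k_r$. By Proposition~\ref{prop:ode}, there is a constant $B$ such that, if $p>B$, each $g_I$ satisfies an equation $Q_I=0$ of order and degree at most $B$. This is trivial if $r=L$. We put all primes $p\le\max(B,2Ln)$ into $\mathcal B_n$.

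\medskip\noindent\textbf{Describing $\mathbf p$ by a bounded number of parameters.}
Choose $Q_I$ of least order $o_I$, and then of least degree in its last variable. As $p>B$, its derivative in that variable is a nonzero polynomial, and by minimality it does not vanish at $g_I$. Let $\theta(X)$ be the tuple of $O(1)$ rational functions that consists of
\begin{itemize}
\item the function $X$ and the coefficients of all the $Q_I$,
\item the functions $\vartheta^jg_I$ for $0\le j\le o_I$, and
\item the reciprocals of these derivatives of the $Q_I$, evaluated at $g_I$.
\end{itemize}
Differentiating the equations gives $\vartheta\theta=\Psi(\theta)$. Here $\Psi$ is a tuple of integer polynomials of size $O(n)$ that depends only on $n$, $B$ and the orders $o_I$. By iteration, for $j\le2h$, the function $\vartheta^jg_I$ is a universal integer polynomial in $\theta$ of size $n^{O(1)}$.

Choose $x_0\in\F^\times$ at which $\theta$ is regular and $\mathbf p_{I_0}$ is nonzero. Consider the following linear system for a vector $\mathbf q\in\F[X]^N$ of degree at most $h$:
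\[
\vartheta^j(\mathbf q_I-g_I\mathbf q_{I_0})(x_0)=0\qquad\text{for all }I\text{ and }0\le j\le2h .
\]
Since $p>2h$, it says that $\mathbf q_I\mathbf p_{I_0}-\mathbf p_I\mathbf q_{I_0}$ vanishes to order $2h+1$ at $x_0$, and hence identically. As the entries of $\mathbf p$ are coprime, the solutions are exactly the scalar multiples of $\mathbf p$.

The matrix of this system is the value at $\theta(x_0)$ of a matrix $\mathbf M(\theta)$ of integer polynomials of size $n^{O(1)}$, with $N(h+1)$ columns. For each set $\mathcal I$ of $N(h+1)-1$ rows, the signed maximal minors of those rows are the coefficients of a vector $\mathbf q^{\mathcal I}(\theta)$ of polynomials in $X$. At $\theta(x_0)$, each $\mathbf q^{\mathcal I}$ is a scalar multiple of $\mathbf p$, and at least one is nonzero.

\medskip\noindent\textbf{The equations to be lifted.}
For a partition $\Pi$ of $[L]$, contraction with a vector $\mathbf q$ defines a linear map
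\[
\mathbf T_\Pi(\mathbf q):\ \F[X]/(X^n-1)\otimes\textstyle\bigwedge^{r-1}(\F^L)^*\longrightarrow\F[X]/(X^n-1)\otimes\F^L/V_\Pi .
\]
In bases defined over $\Z$, its matrix has dimensions $O(n)$, and its entries are integer linear forms in the coefficients of $\mathbf q$. Suppose that for each $s\in H$, the vector $\mathbf q(s)$ is the nonzero Pl\"ucker vector of a subspace $\mathcal W(s)$. Then the Chinese remainder theorem gives
\begin{equation}\label{eq:rank}
\operatorname{rank}\mathbf T_\Pi(\mathbf q)=\sum_{s\in H}\operatorname{rank}\bigl(\mathcal W(s)\to\F^L/V_\Pi\bigr).
\end{equation}
The same formula holds over any field with $n$ distinct $n$th roots of unity.

Let $\varrho_\Pi=\operatorname{rank}\mathbf T_\Pi(\mathbf p)\le Ln$. Impose on $\theta$ the following equations, for all $\mathcal I$ and $\Pi$.
\begin{enumerate}[label=(E\arabic*)]
\item The vector $\mathbf q^{\mathcal I}(\theta)$ satisfies the Pl\"ucker relations identically in $X$.
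\item All minors of $\mathbf T_\Pi(\mathbf q^{\mathcal I}(\theta))$ of order $\varrho_\Pi+1$ vanish.
\end{enumerate}
These are integer polynomials of size $n^{O(1)}$ in $O(1)$ variables, and $\theta(x_0)$ is a solution. The system depends only on $n$, $r$, $h$, $I_0$, the orders $o_I$ and the ranks $\varrho_\Pi$. In particular, it does not record which partition occurs at which point. For each $n$ there are therefore only $n^{O(1)}$ possible systems. Add to $\mathcal B_n$ the primes that Lemma~\ref{lem:primes} excludes for any of them. Then $\sum_{p\in\mathcal B_n}\log p\le n^{O(1)}$, as required.

\medskip\noindent\textbf{Lifting the codewords.}
Let $p\notin\mathcal B_n$. Then $\theta(x_0)$ lifts to a solution over some ring $\mathcal O$. After scaling by a unit, one of the $\mathbf q^{\mathcal I}$ becomes a vector $\tilde{\mathbf p}\in\mathcal O[X]^N$ of degree $h$ that reduces to $\mathbf p$. Viewed as forms of degree $h$, the entries of $\mathbf p$ have no common zero on $\PP^1$. So by (E1), $\tilde{\mathbf p}$ defines a subbundle $\widetilde{\mathcal W}$ of the trivial bundle of rank $L$ on $\PP^1_{\mathcal O}$. Its reduction $\mathcal W$ is the subbundle generically spanned by $F_1,\dots,F_r$.

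By Hensel's lemma, $H$ lifts to the group of $n$th roots of unity $\tilde s$ in $\mathcal O$. For each $s$ and $\Pi$, the map $\widetilde{\mathcal W}(\tilde s)\to\mathcal O^L/V_\Pi$ has rank at least that of its reduction. By (E2) and~\eqref{eq:rank}, the sum of these ranks over $s$ is at most the sum for the reductions. So the ranks agree for every $s$ and $\Pi$.

In particular, the image $N_s$ of $\widetilde{\mathcal W}(\tilde s)$ in $\mathcal O^L/V_{\Pi_s}$ is a direct summand. Hence the sheaf
\[
\widetilde{\mathcal E}^+=\ker\Bigl(\widetilde{\mathcal W}\to\bigoplus_{s\in H}N_s\Bigr)
\]
is flat over $\mathcal O$, and its reduction $\mathcal E^+$ is the subsheaf of $\mathcal W$ cut out by the conditions $F(s)\in V_{\Pi_s}$. The reduced basis $F_1,\dots,F_r$ splits $\mathcal E^+$ into line bundles of degrees $-k_1,\dots,-k_r$. Since $k'>k_r$, we have $H^1(\PP^1,\mathcal E^+(k'-1))=0$. So every section of $\mathcal E^+(k'-1)$ lifts to a section of $\widetilde{\mathcal E}^+(k'-1)$.

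The vector $f$ is such a section. Its lift consists of $L$ polynomials of degree less than $k'$ with all the required coincidences. They are distinct because their reductions are. Their coefficients and the lift of $\zeta$ generate a finitely generated field of characteristic zero. Embedding this field in $\CC$ completes the proof.
\end{proof}

\end{document}
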